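\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Non-uniqueness of Leray--Hopf solutions from smooth data for a supercritical active scalar equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the incompressible porous media equation with fractional dissipation of small positive order, and no forcing, has infinitely many Leray--Hopf solutions with the same $C^\infty$ initial datum. The classical solution blows up in finite time. We then use the energy stored in the singularity to continue it in many different ways by convex integration.
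\end{abstract}

\section{Introduction}

Let $\T=\R/2\pi\Z$ and $\Lambda=(-\Delta)^{1/2}$. We study the active scalar equation
\begin{equation}\label{e:equation}
\begin{aligned}
\partial_t\theta+T\theta\cdot\grad\theta+\Lambda^\alpha\theta&=0 \qquad\text{in }\T^2\times(0,\infty),\\
\theta(\cdot,0)&=\theta_{\rm in},
\end{aligned}
\end{equation}
in which the velocity is given by Darcy's law. That is, $T$ is the Fourier multiplier with symbol
\[
m(\xi)=\frac{(\xi_1\xi_2,\,-\xi_1^2)}{|\xi|^2},\qquad m(0)=0 .
\]
This is the dissipative porous media equation of \cite{CCGO}. Like the quasi-geostrophic drift $R^\perp$, the operator $T$ is a divergence free singular integral of order zero. The two equations have the same scaling, maximum principle and energy inequality.

For $\alpha\ge1$ smooth data give global smooth solutions \cite{CV,KNV,CCGO}. For $\alpha$ slightly below $1$, Silvestre \cite{S} proved that solutions of the quasi-geostrophic equation are smooth after a waiting time, and observed that the argument applies to general drifts of this kind. Dabkowski \cite{D} obtained eventual regularity for every $\alpha\in(0,1)$, for a class of drifts which contains $T$. These results say nothing about what happens during the waiting time. One would like to know whether a smooth solution can break down (see the discussion in \cite{SVZ}) and, if it does, whether the equation and the energy inequality still determine the evolution. We show that for small $\alpha$ they do not.

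We prove the following two theorems, in which $\alpha_0>0$ and $\beta>0$ are absolute constants.

\begin{thm}\label{t:main}
Let $0<\alpha\le\alpha_0$. There are $\theta_{\rm in}\in C^\infty(\T^2)$, times $0<t_*<t^*$, and a continuum of global Leray--Hopf solutions of \eqref{e:equation} with datum $\theta_{\rm in}$, with the following properties. They coincide on $[0,t_*]$, and at each time $t\in(t_*,t^*]$ their $L^2$ norms are pairwise different. On $\T^2\times[0,t^*]$ they are continuous, belong to $L^\infty_tC^\beta_x$, and satisfy the energy inequality between every pair of times.
\end{thm}

\begin{thm}\label{t:main2}
The common part $\theta$ of these solutions is $C^\infty$ in $\T^2\times[0,t_*)$, belongs to $C([0,t_*];C^{1/2})$, and satisfies $\limsup_{t\to t_*}\norm{\grad\theta(t)}_{L^\infty}=\infty$.
\end{thm}

Theorem \ref{t:main} is the main result. By weak--strong uniqueness it cannot hold without a singularity such as the one in Theorem \ref{t:main2}. In the earlier examples of non-uniqueness in the Leray--Hopf class that we know of, the singularity is put in from the start. Either the datum is rough, as in \cite{CDD,DR} for the hypodissipative Navier--Stokes equations and in \cite{HWY}, or there is a singular force \cite{ABC,CFMS}. The weak solutions of the inviscid porous media equation in \cite{CFG,IV} can leave a smooth solution, but only by increasing the $L^2$ norm. To our knowledge, Theorem \ref{t:main} is the first example of non-uniqueness of Leray--Hopf solutions from smooth data for an unforced, dissipative, incompressible fluid equation.

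The singularity is a superposition of waves of increasing frequency, each one amplified by the previous one. This mechanism is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}, who used it for the inviscid equation with a force (see also \cite{AlBC}). Zheng \cite{Z} and Dai \cite{Dai}, following ideas from \cite{O}, removed the force in the inviscid case. Like them, we seed every wave at time zero and correct an expansion with exponentially small error to an exact solution. They solve for the non-oscillating corrections backward in time, and a power of $\Lambda$ makes this too expensive. We solve for them forward in time, in a class of functions which does not see the instability of the previous wave.

The continuation uses convex integration in the form of \cite{DS,IV}. It starts from a subsolution whose energy gap vanishes at the initial time, as in \cite{DaS,CDD}. The difficulty is that the state at time $t_*$ is not at our disposal, since it has to come from a smooth unforced solution. The main new point is that this state is itself a source of energy at all small time scales. After $t_*$, a very small flux can damp the $n$th wave slightly. The energy released is enough to pay for erasing the $(n+1)$th wave altogether. Repeating this from $n=\infty$ downward produces the subsolution.

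By a \emph{Leray--Hopf solution} we mean a distributional solution $\theta$, weakly continuous in time with values in $L^2$, such that
\begin{equation}\label{e:energy}
\int\theta^2(t_2)+2\int_{t_1}^{t_2}\!\!\int|\Lambda^{\alpha/2}\theta|^2\le\int\theta^2(t_1)
\end{equation}
for $t_1=0$ and almost every $t_1>0$, and all $t_2>t_1$. Integrals over tori are normalized to be averages.

The result has three limitations. The constant $\alpha_0$ is very small, so the slightly supercritical range is not reached. We do not claim that the solutions satisfy the level set energy inequalities of \cite{S}, or that they are vanishing viscosity limits. Finally, both halves of the proof use that $m$ is not odd, and we prove nothing about the quasi-geostrophic equation itself. On the other hand, the theorems hold for the porous media equation in $\T^3$, by taking solutions independent of one horizontal variable.

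\section{Preliminaries}

Here we state the tools used in the construction. They are proved in the appendix. We work with the equation
\begin{equation}\label{e:sub}
\partial_t\theta+T\theta\cdot\grad\theta+\nu\Lambda^\alpha\theta=\dv F,
\end{equation}
where $0<\nu\le1$ and $0<\alpha\le1/100$. If $F=0$, then $\nu^{-1}\theta(x,t/\nu)$ solves \eqref{e:equation}, so we are free to choose $\nu$. A constant $C$ which appears as an exponent is always absolute. Multiplicative constants may depend on $\alpha$.

\subsection*{Phases and frames}

Let $l\le2$ and $K_1,\dots,K_l\in\Z^2$. On $\T^{2+l}$, with points $p=(y,s_1,\dots,s_l)$, we write
\[
\iota z=(z,K_1\cdot z,\dots,K_l\cdot z),\qquad D=\grad_y+\sum_iK_i\,\partial_{s_i},
\]
and we denote the full gradient by $\partial$. We call $s_i$ a \emph{phase} with vector $K_i$. The \emph{leaf} through $p$ is $\{p+\iota z:z\in\T^2\}$, and $D$ is the gradient along the leaves. The \emph{physical leaf} is the one through $0$. We let $S_r$ be the complex strip $\max_i|\im p_i|<r$, and $|f|_r=\sup_{S_r}|f|$. All functions on strips are holomorphic.

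A \emph{frame of type} $(M,\rho)$ is a map $X:\T^{2+l}\to\T^2$ which is an area preserving diffeomorphism on each leaf, such that $X(p)-y$ is a periodic function, holomorphic in $S_\rho$, and $|DX|_\rho\le M$. We always assume that $\rho\le1$ and that $M$ is large, and we put $\rho_*=\rho M^{-3}$. A frame remains a frame if we add a phase on which it does not depend.

Through $X$, a function $f$ on $\T^{2+l}$ defines one function of $x\in\T^2$ for each leaf. If $a$ is the symbol $m$ or $|\xi|^\alpha$, we let $a^Xf$ be the result of applying the multiplier $a$ on each leaf. We also write $T^X$ and $\Lambda_X^\alpha$ for these operators, and
\[
V[f]=(DX)^{-1}T^Xf .
\]
Then $D\cdot V[f]=0$, and $Tf\cdot\grad g$ corresponds to $V[f]\cdot Dg$.

\begin{lemma}\label{l:bound}
Let $\kappa\ge3+\sum|K_i|$ and $L=\kappa^{4\alpha}\log\kappa$. For $r\le\rho_*$,
\[
|a^Xf|_r\le CM^3\big(L|f|_r+\kappa^{-1}|\partial f|_r\big).
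\]
\end{lemma}

The next lemma says that on a fast oscillation $a^X$ is local up to an exponentially small error. This allows us to use weights $e^\Phi$ with a very large range.

\begin{lemma}\label{l:local}
Let $X$ be a frame on $\T^{2+l}$, let $\Phi$ be a real function on $\T^{2+l}$, and let $0<\delta<r\le\rho_*/10$. Assume that $B\ge\max(M,\delta^{-1},\sum|K_i|,|\partial\Phi|_r)$. Add a phase $s$ with vector $K$, where $|K|\ge B^{C}$ for a large absolute $C$, and let $\xi=(DX)^{-\top}K$. Then for $g=\sum_{j\ne0}g_j(p)e^{ijs}$,
\[
a^X(e^\Phi g)=e^\Phi\Big(\sum_{j\neq 0}a(j\xi)g_je^{ijs}+Rg\Big)+R'g .
\]
Here $R$ and $R'$ are real linear operators which commute with translations in $s$, and
\[
|Rg|_{r-\delta}\le|K|^{-1/4}|g|_r,\qquad |R'g|_{r-\delta}\le e^{-B}|e^\Phi g|_r .
\]
\end{lemma}

\subsection*{The equation for a perturbation}

Let $\theta$ be a smooth solution of \eqref{e:sub}, and let $X$ be the flow of $T\theta$, with $X(y,0)=y$. We say that $\theta$ is \emph{of type} $(M,\rho)$ if at each time $X$ is a frame of type $(M,\rho)$ on $\T^2$ and $|\grad(\theta\circ X)|_\rho\le M$. Add one phase $s$ with vector $K$ and define
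\[
\LL f=V[f]\cdot D(\theta\circ X)+\nu\Lambda^\alpha_Xf,\qquad \NN(f,g)=V[f]\cdot Dg .
\]
Suppose that $w(y,s,t)$ solves
\begin{equation}\label{e:lifted}
\partial_tw+\LL w+\NN(w,w)=D\cdot U .
\end{equation}
Define $v$ and $F'$ by $v\circ X=w$ and $F'\circ X=DX\,U$ on the physical leaf $s=K\cdot y$. Then $\theta+v$ solves \eqref{e:sub} with $F+F'$ in place of $F$.

Let $\av f$ be the average of $f$ in the last phase. Given $\kappa\ge3+|K|$, we set
\[
|f|_r'=|f|_r+\rho_*|\partial f|_r,\qquad \norm f_r=|f|_r'+\kappa^{1/8}|\av f|_r' .
\]

\begin{lemma}\label{l:onephase}
Let $L=\kappa^{4\alpha}\log\kappa$ and $\Gamma=(M/\rho)^CL$. For $0<r'<r\le\rho_*$ we have $|V[f]|_r\le\Gamma\norm f_r$, $|K\cdot V[f]|_r\le\Gamma\kappa^{7/8}\norm f_r$, and
\[
\norm{\LL f}_{r'}\le M^C\Big(L+\frac1{\kappa(r-r')}\Big)\norm f_r,\qquad
\norm{\NN(f,g)}_{r'}\le\frac{\Gamma\kappa^{7/8}}{r-r'}\norm f_r\norm g_r .
\]
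\end{lemma}

Two features of these estimates are essential. The bound for $\LL$ does not involve $\rho$, and the power of $\kappa$ in the bound for $\NN$ is less than one.

\subsection*{An abstract Cauchy problem}

\begin{lemma}\label{l:ck}
There is an absolute constant $C_0$ with the following property. Consider a scale of Banach spaces with norms $\norm\cdot_r$ nondecreasing in $r\in(0,r_0]$. Let $\FF(t,f)$ be continuous in $t\in[0,t_0]$, where $t_0\le2$. Let $\lambda\ge1$ and $0<\eps<r_0/C_0$. Assume that
\[
\norm{\FF(t,f)-\FF(t,g)}_{r'}\le\Big(\lambda+\frac\eps{r-r'}\Big)\norm{f-g}_r
\]
whenever $r'<r$ and $\norm f_r,\norm g_r\le R$. Assume also that $\norm{\FF(t,0)}_{r_0}\le E(t)$, where $e^{-C_0\lambda t}E(t)$ is positive and nondecreasing and $C_0E(t_0)\le R$. Then the problem $\partial_tf=\FF(t,f)$, $f(0)=0$ has a unique solution on $[0,t_0]$, and $\norm{f(t)}_{r_0-C_0\eps}\le C_0E(t)$.
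\end{lemma}

\subsection*{From subsolutions to solutions}

We call a solution $(\theta,F)$ of \eqref{e:sub} a \emph{subsolution}. In the next statement the time variable is called $\tau$. We say that a subsolution has \emph{size} $B(\tau)$ if at each time
\[
\norm\theta_{C^6}+\norm{\partial_\tau\theta}_{C^6}+\norm F_{L^\infty}+\norm{\grad_{x,\tau}F}_{L^\infty}\le B(\tau).
\]

\begin{prop}\label{p:ci}
For every $q\ge1$ there is $\beta=\beta(q)\in(0,1/100]$ such that the following holds if $\alpha\le\beta$ and $\tau_*$ is small. Let $(\bar\theta,\bar F)$ be a subsolution of size $\tau^{-q}$ on $(0,\tau_*]$. Let $e(\tau)$ be a smooth function with
\[
\tau^q\le e\le1,\qquad|e'|\le\tau^{-q},\qquad|\bar F|\le e/20 .
\]
Then there is a continuous distributional solution $\theta$ of \eqref{e:sub} with $F=0$ such that for every $\tau\in(0,\tau_*]$,
\[
\int\theta^2=\int\bar\theta^2+e,\qquad\norm{\theta-\bar\theta}_{C^\beta}\le Ce^{1/2}\tau^{-1/8},
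\]
\[
\int|\Lambda^{\alpha/2}\theta|^2\le\int|\Lambda^{\alpha/2}\bar\theta|^2+Ce\,\tau^{-1/4}.
\]
\end{prop}

\section{Proofs}

We first construct the waves, then prove Theorem \ref{t:main2}, and finally Theorem \ref{t:main}. The singular time for \eqref{e:sub} will be $t=1$.

Let $Q$ be a large absolute constant, let $\alpha\le Q^{-5}$, and let $k_0$ be large depending on $Q$ and $\alpha$. The exponents $C$ below do not depend on $Q$, and $Q$ is taken large compared with all of them. We define $A_0=k_0^{1/Q}$ and
\[
A_n=k_{n-1}^Q,\qquad k_n=A_n^Q,\qquad\sigma_n=A_n^{-1/10},\qquad\tau_n=A_n^{-9/10},\qquad\nu=1/k_1 .
\]
The $n$th wave will have frequency $k_n$ and gradient $A_n$ at time $1$, and will be tilted by an angle $\sigma_n$ from the vertical.

We start from $\theta_0=0$. Given $\theta_{n-1}$, with flow $X_{n-1}$, let $K_n$ be an integer vector closest to
\[
k_n\,DX_{n-1}(0,1)^\top\big((-1)^{n+1}\sin\sigma_n,\ \cos\sigma_n\big).
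\]
The wave vector and the amplitude along the particle with label $0$ are defined by $\xi_n(t)=DX_{n-1}(0,t)^{-\top}K_n$ and
\begin{equation}\label{e:amplitude}
\dot z_n=-\big(m(\xi_n)\cdot\grad\theta_{n-1}(X_{n-1}(0,t),t)+\nu|\xi_n|^\alpha\big)z_n,\qquad z_n(1)=A_n/k_n .
\end{equation}

\begin{prop}\label{p:waves}
Let $\gamma_1=0$, and for $n\ge2$ let $\gamma_n(t)$ be smooth functions with $0\le\gamma_n\le1/k_n$. There are real functions $w_n(y,s,t)$ and $Z_n(y,t)$, defined for $0\le t\le1+\tau_{n-1}$, such that if
\[
\theta_n=\theta_{n-1}+v_n,\qquad v_n(X_{n-1}(y,t),t)=w_n(y,K_n\cdot y,t),
\]
then the following holds for all $n\ge1$.
\begin{itemize}
\item[(a)] $\theta_{n-1}$ is of type $(A_{n-1}^3,k_{n-1}^{-2})$. The function $w_n$ solves \eqref{e:lifted} for $\theta_{n-1}$ and $K_n$, with $U_n=\gamma_nZ_n\cos s\,K_n/|K_n|^2$. The function $v_n(\cdot,0)$ is odd.
\item[(b)] $Z_n(0,t)=z_n(t)$. With $r=k_{n-1}^{-3}$ and $\kappa=k_{n-1}k_n$,
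\[
\norm{w_n}_r+|Z_n|_r\le\frac{k_{n-1}A_n}{k_n},\qquad|w_n-Z_n\sin s|_r\le k_n^{-11/10},\qquad|\partial_tZ_n|_r\le1 .
\]
\item[(c)] At every $t\in[0,1]$ for which $z_n|\xi_n|>1$, the first component of $(-1)^{n+1}\xi_n/|\xi_n|$ is at least $\sigma_n/2$.
\item[(d)] If $n\ge2$, then $|w_n|_r\le\exp(-A_{n-1}^{1/11})$ for $t\le1-A_{n-1}^{-1/2}$, and $z_n\ge A_n/(2k_n)$ for $|t-1|\le\tau_{n-1}$.
\end{itemize}
\end{prop}

\begin{proof}
For $n=1$ we take $Z_1=z_1(t)$ and $w_1=z_1(t)\sin s$. This plane wave is an exact solution. The bounds hold because $\nu|K_1|^\alpha\le1$.

Assume the statement for $n$. To lighten the notation we write
\[
P=k_{n-1},\quad A=A_n,\quad k=k_n,\quad A'=A_{n+1},\quad k'=k_{n+1}.
\]
Each of these numbers is the $Q$th power of the previous one. In the same way we drop the index $n$ from $w,Z,K,\xi,z,\sigma$, and use a prime for the index $n+1$. Since $\alpha\le Q^{-5}$, every factor $L$ below, and also $|\xi'|^\alpha$, is at most $P$.

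\medskip\noindent\textbf{Step 1. The flow of $\theta_n$.}

By (b) and Lemma \ref{l:onephase}, $|V[w]|\le P^CA/k$ and $|K\cdot V[w]|\le k^{-1/9}$ in $S_{P^{-3}}$. Let $Y(p,t)$ be the flow on $\T^3$ of the vector field $\iota V[w]$. It preserves each leaf and the area on it. In $S_{P^{-3}/2}$, both $Y$ and its inverse are within $2k^{-1/9}$ of the identity, and the $y$ component of $Y$ is within $P^CA/k$ of $y$. Let
\[
\hat X=X_{n-1}\circ Y,\qquad\Theta=(\theta_{n-1}\circ X_{n-1}+w)\circ Y .
\]
By Cauchy's estimates, $\hat X$ is a frame of type $(AP^C,P^{-3}/4)$ and $|D\Theta|\le A^2P^C$. The restrictions of $\hat X$ and $\Theta$ to the physical leaf are $X_n$ and $\theta_n\circ X_n$. Therefore $\theta_n$ is of type $(A^3,k^{-2})$.

Lemma \ref{l:local} with $\Phi=0$, Lemma \ref{l:bound} and (b) give
\[
T^{X_{n-1}}w=m(DX_{n-1}^{-\top}K)\,Z\sin s+O(P^Ck^{-11/10})\quad\text{in }S_{P^{-3}/2}.
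\]
We apply $\grad_x=DX_{n-1}^{-\top}D$ to this identity and to $w$, and evaluate at $Y(0,t)=O(k^{-1/9})$. We obtain that at the point $X_n(0,t)$,
\begin{equation}\label{e:center}
\grad\theta_n=z\,\xi+O(P^C),\qquad\grad T\theta_n=z\,m(\xi)\otimes\xi+O(P^C).
\end{equation}
Here $(\grad u)_{ij}=\partial_ju_i$. The last component of $Y^{-1}$ is $s+O(k^{-1/9})$. Applying $\grad_x$ to it in the same way shows that $\zeta(t)=DX_n(0,t)^{-\top}K$ satisfies $|\zeta-\xi|\le k^{-1/10}|\xi|$. Hence \eqref{e:center} also holds with $\zeta$ in place of $\xi$.

\medskip\noindent\textbf{Step 2. Amplification of the next wave.}

We assume that $n$ is odd. Otherwise one changes the sign of all the angles. Let $G=z|\zeta|$, and write
\[
\zeta=|\zeta|(\sin\varphi,\cos\varphi),\qquad\xi'=|\xi'|(\sin\psi,\cos\psi),\qquad\vartheta=\varphi-\psi .
\]
Both $\zeta$ and $\xi'$ solve $\dot\eta=-(\grad T\theta_n)^\top\eta$. This matrix has zero trace, so $\det(\zeta,\xi')$ is constant and $\vartheta\in(0,\pi)$ for all times. From \eqref{e:center} and \eqref{e:amplitude},
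\begin{align}
\frac{\mathrm d}{\mathrm dt}\frac{\cot\vartheta}{|\zeta|^2}&=\frac{G\sin\varphi+O(P^C)}{|\zeta|^2},\label{e:cot}\\
\dot\psi&=G\sin\varphi\sin^2\vartheta+O(P^C),\label{e:psi}\\
\frac{\mathrm d}{\mathrm dt}\log z'&=-G\sin\psi\sin\vartheta+O(P^C).\label{e:growth}
\end{align}
For \eqref{e:cot} we differentiated $\zeta\cdot\xi'/|\zeta|^2$ and used $\cot\vartheta=\zeta\cdot\xi'/\det(\zeta,\xi')$.

The logarithmic derivatives of $z$ and $\xi$ are $O(P^C)$. Thus for $|t-1|\le A^{-1/2}$ the ratios $G/A$, $\varphi/\sigma$ and $|\zeta|/k$ are $1+o(1)$, where $o(1)\to0$ as $k_0\to\infty$. Also $\psi(1)=-(1+o(1))\sigma'$ and $\cot\vartheta(1)=(1+o(1))/\sigma$. At all times $P^{-1}\le|\zeta|/k\le P$, and by (c) we have $G\sin\varphi\ge-2$ on $[0,1]$. Let $t_1=1-A^{-1/2}$.

For $t\le t_1$, integrating \eqref{e:cot} gives $-\cot\vartheta\ge P^{-C}A^{2/5}$. Hence $\pi-\vartheta\le P^CA^{-2/5}$, which is much smaller than $\sigma$. By (c), $-\sin\psi>0$ whenever $G>2$. So the right hand side of \eqref{e:growth} is at least $-P^C$.

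For $t_1\le t\le1$, \eqref{e:cot} gives $|\cot\vartheta|\le2A^{2/5}$. By \eqref{e:psi}, $A^{1/10}/20\le\dot\psi\le2A\sigma$. Thus $\varphi-\pi<\psi\le\psi(1)$, and
\begin{equation}\label{e:tilt}
-\sin\psi\ge\sigma'/2\qquad\text{on }[t_1,1].
\end{equation}
Again the right hand side of \eqref{e:growth} is at least $-P^C$. Moreover $\psi$ crosses the interval $[-3\pi/4,-\pi/4]$. This takes time at least $1/(2A\sigma)$, during which the right hand side of \eqref{e:growth} is at least $A/4$.

For $|t-1|\le\tau_n=1/(A\sigma)$, \eqref{e:cot} gives $\cot\vartheta=(1+o(1))/\sigma$. The right hand side of \eqref{e:growth} is then $O(A\sigma^2)$, so $z'=(1+o(1))A'/k'$.

Altogether,
\begin{equation}\label{e:gain}
z'\le2A'/k'\ \text{ on }[0,1+\tau_n],\qquad z'\le\exp(-A^{1/10}/10)\ \text{ on }[0,t_1].
\end{equation}
Together with \eqref{e:tilt}, this proves (c) and the second half of (d) for $n+1$.

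\medskip\noindent\textbf{Step 3. The envelope.}

We now work in the frame $\hat X$ on $\T^3$ and add a second phase $s'$ with vector $K'$. Let $\hat V$ be the corresponding velocity operator, and $\hat\LL f=\hat V[f]\cdot D\Theta+\nu\Lambda^\alpha_{\hat X}f$. Put
\[
\hat\xi=D\hat X^{-\top}K',\qquad b=m(\hat\xi)\cdot D\hat X^{-\top}D\Theta,\qquad d=\nu(\hat\xi\cdot\hat\xi)^{\alpha/2}.
\]
In a strip of width $A^{-C}$, the functions $b$ and $d$ and their gradients are bounded by $A^{C_1}$ for some absolute $C_1\geq 1$, and $\re d\ge0$. We define
\[
\Phi(p,t)=\log z'(0)+A^{3C_1}\sum_{i=1}^3(\cos p_i-1)-\int_0^t(b+d)(p,t')\dd t' .
\]
By \eqref{e:amplitude}, $e^{\Phi(0,t)}=z'(t)$. For $p\in[-\pi,\pi]^3$,
\[
\Phi(p,t)-\Phi(0,t)\le4A^{C_1}|p|-A^{3C_1}|p|^2/5\le1/2 .
\]
Hence there is $r_0=A^{-C}$ such that $|e^{\Phi(t)}|_{r_0}\le3z'(t)$ and $|\partial\Phi|_{r_0}\le A^C$. We take $r_0$ small enough for Lemma \ref{l:local} to apply to $\hat X$.

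Let $C_2$ be a large absolute constant and
\[
E(t)=\sup_{t'\le t}\ z'(t')\exp\big(P^{C_2}(t-t')\big).
\]
By \eqref{e:gain},
\begin{equation}\label{e:E}
E\le3A'/k'\ \text{ on }[0,1+\tau_n],\qquad E\le\exp(-2A^{1/11})\ \text{ on }[0,t_1].
\end{equation}

\medskip\noindent\textbf{Step 4. The equation for the average.}

Let $\delta=k^{-1/10}$ and $r_0/2\le r\le r_0$. We claim that if $h(p,t)$ does not depend on $s'$ and $|h(t)|_r\le E(t)$, then the solution of
\begin{equation}\label{e:mean}
\partial_tf+\hat\LL f=h,\qquad f(0)=0
\end{equation}
satisfies $|f(t)|_{r-\delta}\le k^CE(t)$. The point is that the growth rate is only $P^C$, although $\grad\theta_n$ has size $A$.

On each leaf, \eqref{e:mean} is the linearization of \eqref{e:sub}, written in the coordinates $\hat X$. In the coordinates $X_{n-1}$ the same equation reads
\[
\partial_t\tilde f+\LL\tilde f+\NN(w,\tilde f)+\NN(\tilde f,w)=h\circ Y^{-1},\qquad f=\tilde f\circ Y,
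\]
where $\LL$ and $\NN$ correspond to $\theta_{n-1}$ and $K$. Since $k^{-1/9}$ is much smaller than $\delta$, we have $\norm{h\circ Y^{-1}}_{r-\delta/2}\le k^CE$. By Lemma \ref{l:onephase} and (b), Lemma \ref{l:ck} applies with $\lambda=P^C$, $\eps=k^{-1/9}$ and $R=\infty$. This fixes $C_2$. Composing the solution with $Y$ proves the claim.

\medskip\noindent\textbf{Step 5. An approximate solution.}

We look for an approximate solution of
\begin{equation}\label{e:two}
\partial_tW+\hat\LL W+\hat V[W]\cdot DW=D\cdot\big(\gamma_{n+1}e^\Phi\cos s'\,K'/|K'|^2\big)=:e^\Phi g_* .
\end{equation}
Now $D$ includes $K'\partial_{s'}$, and $\av\cdot$ is the average in $s'$. We have $\av{g_*}=0$ and $|g_*|_{r_0}\le C/k'$. We write $W=e^\Phi g+f$, where $\av g=0$ and $f$ does not depend on $s'$. By Lemma \ref{l:local} with $B=k^2$ and the definition of $\Phi$,
\begin{align*}
(\partial_t+\hat\LL)(e^\Phi g)&=e^\Phi\big(\partial_tg+d\,(|\partial_{s'}|^\alpha-1)g+R_1g\big)+O(e^{-k}|g|_r),\\
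\hat V[e^\Phi g]&=e^\Phi V_1g+O(e^{-k}|g|_r)
\end{align*}
in $S_{r-\delta}$. Here $R_1g$ and $V_1g$ are linear in $g$, have zero average, and satisfy
\begin{gather*}
|R_1g|_{r-\delta}\le k^Ck'^{-1/4}|g|_r,\qquad|V_1g|_{r-\delta}\le k^C|g|_r,\\
|K'\cdot V_1g|_{r-\delta}\le k^Ck'^{3/4}|g|_r .
\end{gather*}
The last estimate holds because $\hat\xi\cdot m(\hat\xi)=0$.

Let $J=(e^\Phi V_1g+\hat V[f])\cdot D(e^\Phi g+f)$. We define a map $(g,f)\mapsto(g^+,f^+)$ by
\begin{align*}
\partial_tg^++d\,(|\partial_{s'}|^\alpha-1)g^+&=g_*-R_1g-e^{-\Phi}(J-\av J),&g^+(0)&=\sin s',\\
\partial_tf^++\hat\LL f^+&=-\av J,&f^+(0)&=0 .
\end{align*}
The first equation is an ordinary differential equation for each Fourier coefficient in $s'$, and $\re d\ge0$. Solving it costs $\delta$ in the width of the strip and a factor $C/\delta$. The second equation is solved by Step 4.

The expression $J$ is a sum of bilinear terms. In $S_{r-\delta}$ they satisfy
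\begin{align*}
e^\Phi V_1g\cdot D(e^\Phi g)&=e^{2\Phi}\,O(k^Ck'^{3/4}|g|_r^2),\\
e^\Phi V_1g\cdot Df+\hat V[f]\cdot D(e^\Phi g)&=e^\Phi\,O(k^Ck'|f|_r|g|_r),\\
\hat V[f]\cdot Df&=O(k^C|f|_r^2).
\end{align*}
The second line has zero average, and the third does not depend on $s'$. Consider the norms
\[
[g,f]_r=\sup_t\big(|g(t)|_r+k'^{1/8}|f(t)|_r/E(t)\big).
\]
Since $|e^\Phi|\le3E$, our map is Lipschitz from the ball $[g,f]_r\le3$ to the norm $[\cdot]_{r-3\delta}$, with constant
\[
k^C\big(k'^{-1/4}+k'^{7/8}\sup E\big)\le k'^{-1/9}.
\]
For the same reasons it moves the point $(\sin s',0)$ by at most $k'^{-1/9}$.

We start from this point and iterate $N=\lfloor k^{1/20}\rfloor$ times. The total loss of width is $3N\delta\le3k^{-1/20}$, which is much smaller than $r_0$. The last two iterates differ by at most $k'^{-N/9}$. The last iterate satisfies
\begin{equation}\label{e:close}
[g-\sin s',f]_{r_0/2}\le2k'^{-1/9},
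\end{equation}
and $W=e^\Phi g+f$ solves \eqref{e:two} in $S_{r_0/2}$ with an error of at most $k'^C(k'^{-N/9}+e^{-k})\le e^{-N}$.

\medskip\noindent\textbf{Step 6. The exact solution.}

Let $w^a(y,s',t)=W(y,K\cdot y,s',t)$ and $Z'(y,t)=e^{\Phi(y,K\cdot y,t)}$. These functions are holomorphic in $S_{k^{-2}}$. There $w^a$ solves \eqref{e:lifted} for $\theta_n$, $K'$ and $U_{n+1}$, with an error of at most $e^{-N}$.

We use the norms of Lemma \ref{l:onephase} with $(M,\rho)=(A^3,k^{-2})$ and $\kappa=kk'$. By \eqref{e:close} and Cauchy's estimates, $\norm{w^a(t)}_{\rho_*}\le CE(t)$, and the error has norm at most $k'e^{-N}$. We apply Lemma \ref{l:ck} to the equation for $w'-w^a$, with zero initial value. By Lemma \ref{l:onephase} we can take $R=1/k'$, $\lambda=A^C$ and $\eps=k'^{-1/9}$. Since $N$ is much larger than $A^C$, we obtain an exact solution $w'$ on $[0,1+\tau_n]$ with
\[
\norm{w'-w^a}_{k^{-3}}\le C_0k'e^{-N}e^{2C_0\lambda}\le e^{-N/2}.
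\]
Now (b) and the first half of (d) follow from \eqref{e:E}, \eqref{e:close} and the bound for $\partial_t\Phi$. Finally $w'=Z'\sin s'$ at time $0$, and $Z'(\cdot,0)$ is even, so $v_{n+1}(\cdot,0)$ is odd.
\end{proof}

We record some consequences in the original variables. The function $\theta_n$ solves \eqref{e:sub} with $F=F_2+\dots+F_n$, where $F_n\circ X_{n-1}=DX_{n-1}U_n$ on the physical leaf. Each $v_n$ has zero mean, because the mean is conserved. By (a), (b), Lemma \ref{l:onephase} and Cauchy's estimates,
\begin{equation}\label{e:euler}
\begin{gathered}
|v_n|+|Tv_n|\le k_n^{-9/10},\qquad|\grad\theta_n|\le A_n^6,\\
\norm{v_n(t)}_{C^j}\le C_jk_n^{Cj}\,|w_n(t)|_{k_{n-1}^{-3}} .
\end{gathered}
\end{equation}

The next lemma shows that the flux $F_n$ removes energy at a rate much larger than its own size.

\begin{lemma}\label{l:pump}
For $n\ge2$ and $1\le t\le1+\tau_n$,
\[
|F_n|\le\gamma_nA_n^{1.01}k_n^{-2},\qquad\int F_n\cdot\grad\theta_{n+1}\ge\gamma_nA_n^{1.99}k_n^{-2}.
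\]
\end{lemma}

\begin{proof}
We keep the notation $P,A,k$. The first estimate follows from (b) and $|K_n|\ge k/P$. For the second,
\[
\int F_n\cdot\grad\theta_n=-\int H(y,K_n\cdot y)\dd y,\qquad H=(\theta_{n-1}\circ X_{n-1}+w_n)\,D\cdot U_n .
\]
The last integral differs from the average of $H$ over $\T^3$ by the sum of the Fourier coefficients $\hat H(-jK_n,j)$ with $j\ne0$. Since $H$ is holomorphic in $S_{P^{-3}}$, this sum is $O(\gamma_ne^{-\sqrt k})$. We have
\[
D\cdot U_n=-\gamma_nZ_n\sin s+\gamma_n\cos s\ K_n\cdot\grad Z_n/|K_n|^2,
\]
which has zero average in $s$. Thus $\theta_{n-1}$ does not contribute to the average of $H$, and by (b)
\[
\int F_n\cdot\grad\theta_n=\frac{\gamma_n}2\int Z_n^2+O(\gamma_nP^CAk^{-21/10}).
\]
By (b) and (d), $Z_n(0,t)\ge A/(2k)$ and $|\grad Z_n|\le P^CA/k$. Hence $\int Z_n^2\ge P^{-C}A^2k^{-2}$. Replacing $\theta_n$ by $\theta_{n+1}$ changes the integral by $-\int v_{n+1}\dv F_n=O(\gamma_nk_{n+1}^{-9/10})$. Both errors are negligible.
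\end{proof}

We now choose the functions $\gamma_n$. Write $\tau=t-1$. Let $e_0(\tau)$ be a smooth nondecreasing function on $(0,\tau_1/4]$ such that
\[
e_0=k_{n+1}^{-1/2}\quad\text{on }[\tau_n/2,\tau_{n-1}/4],\qquad n\ge2 .
\]
On $[\tau_n/4,\tau_n/2]$ we interpolate $\log e_0$ with a fixed smooth monotone profile, so that there
\begin{equation}\label{e:slope}
0\le e_0'/e_0\le C\tau_n^{-1}\log k_{n+2}\le A_n^{0.91}.
\end{equation}
We let $\gamma_n=k_n^2A_n^{-1.99}e_0'$ for $\tau\in[\tau_n/4,\tau_n/2]$, and $\gamma_n=0$ otherwise. Then $\gamma_n$ is smooth, $0\le\gamma_n\le1/k_n$, and $\gamma_n=0$ for $t\le1$. We apply Proposition \ref{p:waves} with this choice.

\begin{proof}[Proof of Theorem \ref{t:main2}]
On $[0,1]$ each $\theta_n$ solves \eqref{e:sub} with $F=0$. By \eqref{e:euler} and interpolation, $\theta=\sum_nv_n$ converges in $C([0,1];C^{1/2})$. By (d) and \eqref{e:euler}, it converges in every $C^j$, uniformly on compact subsets of $[0,1)$. Thus $\theta$ is a smooth solution on $[0,1)$. In particular $\theta(\cdot,0)\in C^\infty$.

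At time $1-A_n^{-1/2}$, \eqref{e:center} gives $\norm{\grad\theta_n}_{L^\infty}\ge A_n/2$, while (d) and \eqref{e:euler} give $\sum_{j>n}\norm{\grad v_j}_{L^\infty}\le1$. Hence $\grad\theta$ is unbounded as $t\to1$. All the solutions constructed below coincide with $\theta$ on $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We first build a subsolution for $t>1$ by erasing the waves one after another. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. For $n\ge2$ we define
\[
\bar\theta=\theta_n+\chi(\tau/\tau_n)\,v_{n+1}\qquad\text{for }\tau_{n+1}\le\tau\le\tau_n .
\]
This function is smooth for $0<\tau\le\tau_2$. By \eqref{e:euler} it is bounded in $C^{1/2}$ and tends uniformly to $\theta(\cdot,1)$ as $\tau\to0$.

For $\tau_{n+1}\le\tau\le\tau_n/2$ we have $\bar\theta=\theta_{n+1}$, and the only flux which is not zero is $F_n$. So $\bar\theta$ solves \eqref{e:sub} with $\bar F=F_n$. Lemma \ref{l:pump} and \eqref{e:slope} give
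\[
|\bar F|\le A_n^{-0.07}e_0,\qquad\int\bar F\cdot\grad\bar\theta\ge e_0' .
\]
For $\tau_n/2\le\tau\le\tau_n$, both $\theta_n$ and $\theta_{n+1}$ solve \eqref{e:sub} with $F=0$. So $\bar\theta$ solves \eqref{e:sub} with
\[
\bar F=\tau_n^{-1}\chi'\,\grad\Delta^{-1}v_{n+1}-\chi(1-\chi)\,v_{n+1}Tv_{n+1}.
\]
By \eqref{e:euler}, $|\bar F|(1+|\grad\bar\theta|)\le k_{n+1}^{-4/5}$. On this interval $e_0=k_{n+1}^{-1/2}$ and $e_0'=0$. Therefore in both cases
\begin{equation}\label{e:budget}
\begin{gathered}
|\bar F|\le\frac{e_0}{100},\\
\frac{\mathrm d}{\mathrm d\tau}\int\bar\theta^2+2\nu\int|\Lambda^{\alpha/2}\bar\theta|^2=-2\int\bar F\cdot\grad\bar\theta\le-e_0'+e_0 .
\end{gathered}
\end{equation}

For $\mu\in[1/2,1]$ let
\[
e(\tau)=\mu\,e_0(\tau)\exp(-4\sqrt\tau).
\]
Then $e_0/3\le e\le e_0\le\tau$, and $|\bar F|\le e/20$. On $[\tau_{n+1},\tau_n]$ the size of $(\bar\theta,\bar F)$ is at most $k_{n+1}^C$. This follows from \eqref{e:euler}, from (b), and from the equation, which controls the time derivatives. Also $e\ge k_{n+2}^{-1/2}/3$ there. Both $k_{n+1}$ and $k_{n+2}$ are fixed powers of $1/\tau_n\le1/\tau$. So the hypotheses of Proposition \ref{p:ci} hold with an exponent $q$ which depends only on $Q$. We set $\beta=\beta(q)$ and $\alpha_0=\min(Q^{-5},\beta)$.

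Let $\theta^\mu$ be the solution given by Proposition \ref{p:ci} for $0<\tau\le\tau_*$, extended by $\theta$ for $t\le1$. Since $\norm{\theta^\mu-\bar\theta}_{C^\beta}\le C\tau^{3/8}$, it is continuous across $t=1$ and bounded in $C^\beta$. Hence it is a distributional solution on $[0,1+\tau_*]$. The energy equality holds on $[0,1]$. For $t>1$ we use \eqref{e:budget} and $e'\le e_0'-2e\tau^{-1/2}$ to get
\[
\frac{\mathrm d}{\mathrm d\tau}\int(\theta^\mu)^2+2\nu\int|\Lambda^{\alpha/2}\theta^\mu|^2\le e\,\big(3-2\tau^{-1/2}+C\tau^{-1/4}\big)\le0,
\]
provided that $\tau_*$ is small, independently of $\mu$. Thus the energy inequality holds between any two times in $[0,1+\tau_*]$. For each $\tau\in(0,\tau_*]$, the quantity $\int(\theta^\mu)^2=\int\bar\theta^2+e$ is strictly increasing in $\mu$.

After time $1+\tau_*$ we continue $\theta^\mu$ by any Leray--Hopf solution. One exists by Galerkin approximation, since $H^{\alpha/2}$ is compactly embedded in $L^2$. Rescaling to $\nu=1$ gives the theorem, with $t_*=\nu$ and $t^*=\nu(1+\tau_*)$.

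The constants were chosen in the following order: first $Q$, then $q$, $\beta$ and $\alpha_0$, and then, for a given $\alpha\le\alpha_0$, the numbers $k_0$ and $\tau_*$.
\end{proof}

\section*{Appendix}

We prove here the statements of Section 2. Let $a$ be one of the two symbols and let $d\in\{0,\alpha\}$ be its degree. On $\T^2$ the multiplier $a$ acts by
\[
f\mapsto\int H(x')\big(f(x-x')-f(x)\big)\dd x' .
\]
For $\Lambda^\alpha$, the kernel $H$ is the periodization of a multiple of $|x|^{-2-\alpha}$. For $T$, its components are second derivatives of the periodic Green function, plus constants which account for the local term. In both cases $H$ is holomorphic in $|\im x|<c\dist(\re x,2\pi\Z^2)$, and bounded there by $C\dist(\re x,2\pi\Z^2)^{-2-d}$. In a frame,
\begin{equation}\label{e:kernel}\tag{A.1}
\begin{gathered}
a^Xf(p)=\int h(p,z)\big(f(p-\iota z)-f(p)\big)\dd z,\\
h(p,z)=H\big(X(p)-X(p-\iota z)\big),
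\end{gathered}
\end{equation}
where $z\in[-\pi,\pi]^2$.

Since $\det DX=1$, we have $|DX^{-1}|\le M$. So for real $p$ the argument of $H$ is at distance at least $|z|/M$ from the lattice. Giving $p$ an imaginary part of size at most $2\rho_*$ changes $DX$ by at most $CM^{-2}$, and the argument of $H$ by at most $C|z|M^{-2}$. Therefore $h$ is holomorphic for $p\in S_{2\rho_*}$, and
\begin{equation}\label{e:kbound}\tag{A.2}
|(\rho_*\partial)^jh(p,z)|\le CM^3|z|^{-2-d}\qquad\text{for }p\in S_{\rho_*},\ j\le2 .
\end{equation}
For the same reason $DX^{-\top}K$ stays in a narrow complex cone around the real vectors, where $a$ is holomorphic.

\begin{proof}[Proof of Lemma \ref{l:bound}]
In \eqref{e:kernel} we bound the difference by $2|f|_r$ if $|z|>\kappa^{-4}$, and by $C\kappa|z||\partial f|_r$ otherwise. Then we use \eqref{e:kbound}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:local}]
Let $\ell=|K|^{-2/3}$. Let $\chi$ be a fixed cutoff of Gevrey class $2$, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$. For $f=e^\Phi g_j$,
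\[
e^{-ijs}a^X(fe^{ijs})=a_j(p)f(p)+\int h(p,z)e^{-ijK\cdot z}\big(f(p-\iota z)-f(p)\big)\dd z,
\]
where $a_j(p)=\int h(p,z)(e^{-ijK\cdot z}-1)\dd z$ and $\iota$ refers to the old phases only. Let $p\in S_{r-\delta}$. We split the last integral using $\chi(z/\ell)$.

In the inner part, $|f(p-\iota z)-f(p)|\le B^C|z||e^{\Phi(p)}||g_j|_r$. This part is therefore $e^{\Phi(p)}O(B^C\ell^{1-d}|g_j|_r)$, and we put it in $R$.

In the outer part, $h(p,z)(f(p-\iota z)-f(p))$ is holomorphic in $z$ in balls of radius $\ell B^{-C}$, and bounded there by $B^C\ell^{-3}|f|_r$. We integrate by parts $\lceil B\rceil$ times in the direction of $K$. The result is at most $(B^C/(\ell|K|))^{B}|K|^3|f|_r\le|K|^{3-B/6}|f|_r$. This part defines $R'$.

It remains to compare $a_j$ with $a(j\xi)$. Suppose first that $p$ is real. In the variable $x'=X(p)-X(p-\iota z)$ we have
\[
a_j(p)=\int H(x')\big(e^{-ijS(x')}-1\big)\dd x',
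\]
where $S(0)=0$, $\grad S(0)=\xi$, $|\grad S|\ge|K|/B$ and $|\grad^2S|\le B^C|K|$. Let $\eta\in\Z^2$ be closest to $j\xi$. Then $a(\eta)$ is given by the same integral with $\eta\cdot x'$ in place of $jS$. We split the difference of the two integrals using $\chi(x'/\ell)$. By Taylor's formula, the inner part is $O(B^C|jK|\ell^{2-d})$. By one integration by parts, the outer part is $O(B^C\ell^{-1-d}/|K|)$. Since $d\le1/100$,
\[
|a_j-a(j\xi)|\le B^C|j||K|^{-0.32}\qquad\text{for real }p .
\]
In $S_{\rho_*}$ the same difference is at most $B^C|j||K|^{0.02}$, by \eqref{e:kbound}. By the three lines theorem it is at most $B^C|j||K|^{-0.28}$ in $S_{\rho_*/10}$. We put this term in $R$ as well.

Finally $|g_j|_r\le e^{-r|j|}|g|_r$, and likewise for $e^\Phi g$. Summing over $j$ in $S_{r-\delta}$ costs a factor $C\delta^{-2}$. All the powers of $B$ are absorbed because $|K|\ge B^C$.
\end{proof}

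\begin{proof}[Proof of Lemma \ref{l:onephase}]
The operators $a^X$, $V$ and $\LL$ commute with $\av\cdot$. By \eqref{e:kbound}, Lemma \ref{l:bound} also holds for the operators with kernels $(\rho_*\partial)^jh$. Together with Cauchy's estimates this gives the bound for $\LL$. It also gives, for $c=V[f]$,
\begin{equation}\label{e:coef}\tag{A.3}
|c|_r\le\Gamma|f|_r',\qquad|\partial c|_{r'}\le\frac\Gamma{r-r'}|f|_r' .
\end{equation}

We claim that if $\av f=0$, then \eqref{e:coef} also holds for $c=K\cdot V[f]$. Apply Lemma \ref{l:bound} to the difference between $f$ and a real translate of $f$, and use \eqref{e:kbound} for the change in the kernel. It follows that a translation of length at most $1/\kappa$ changes $V=V[f]$ by at most $\Gamma\kappa^{-1}|f|_r'$. Let $V_\kappa$ be the mollification of $V$ in $y$ at scale $1/\kappa$. Then
\[
\kappa|V-V_\kappa|_r+|\grad_yV_\kappa|_r\le\Gamma|f|_r' .
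\]
Since $D\cdot V_\kappa=0$, we have $\partial_s(K\cdot V_\kappa)=-\dv_yV_\kappa$. As $K\cdot V_\kappa$ has zero average in $s$, it is bounded by $\Gamma|f|_r'$, and so is $K\cdot V$. The same argument applies to $\partial V$, which satisfies $D\cdot\partial V=0$ and is a sum of operators of the same kind applied to $f$ and $\partial f$. This proves the claim.

Now we write
\[
\NN(f,g)=V[f]\cdot\grad_yg+\big(K\cdot V[f-\av f]\big)\partial_sg+\big(K\cdot V[\av f]\big)\partial_sg .
\]
By \eqref{e:coef} and the product rule, the norm $|\cdot|'_{r'}$ of the first two terms is at most $\Gamma|f|_r'|g|_r'/(r-r')$. In the third term $|f|_r'$ is replaced by $\kappa|\av f|_r'\le\kappa^{7/8}\norm f_r$, but this term has zero average. The estimates for $\NN$ and $K\cdot V$ follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:ck}]
We use the abstract Cauchy--Kowalevski theorem of Nirenberg and Nishida \cite{N} in the following form. Suppose that for $r_1-\delta<r'<r<r_1$, the map $\FF(t,\cdot)$ has Lipschitz constant $C_1/(r-r')$ from the ball $\norm f_r<R_1$ to the norm $\norm\cdot_{r'}$. Suppose also that $\FF$ is continuous in $t$ and that $\norm{\FF(t,0)}_r\le C_1R_1/(r_1-r)$. Then there is a unique solution starting from $0$, with $\norm{f(t)}_r<R_1$ for $t<c(r_1-r)/C_1$, where $c$ is absolute.

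Take $\delta=\eps/\lambda$. On a range of radii of length $\delta$, our hypothesis holds with $C_1=2\eps$. We apply the theorem to the increment of $f$ on successive time intervals $[t_i,t_{i+1}]$ of length at most $c/(5\lambda)$, losing $\delta/2$ in the radius each time. If $x_i$ is the norm of $f(t_i)$, we can take $R_1=x_i+E(t_{i+1})$. Hence $x_{i+1}\le2x_i+E(t_{i+1})$.

Given $t$, choose the intervals so that the last one ends at $t$ and all but the first have length $c/(5\lambda)$. If $C_0$ is large, $E$ grows by a factor of at least $4$ on each full interval. So $x_i\le2E(t_i)$, and the solution stays in the ball of radius $R$. The total loss of radius is at most $C_0\eps$.
\end{proof}

We turn to the convex integration. As in \cite{IV}, one step adds waves in a single direction and corrects one component of the flux.

\begin{lemma}\label{l:step}
There is an absolute constant $C_3\geq 1$ such that the following holds for small $\tau_*$ and every $q\ge1$. Let $B=\tau^{-q}$, and let $(\theta,F)$ be a subsolution of size $B$ on $(0,\tau_*]$. Let $\xi=(1,\pm1)$, and let $h(x,\tau)$ satisfy $0\le h\le1$ and $|\grad_{x,\tau}h|\le B$. Then there is a subsolution $(\theta+v,F^+)$ of size $B^{C_3}$ such that at each time
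\[
|F^+-F-h\,m(\xi)|+\Big|\int(\theta+v)^2-\int\theta^2-\int h\Big|\le B^{-3},
\]
\[
|v|\le C\big(\sup_xh+B^{-3}\big)^{1/2},\qquad\Big|\int v\phi\Big|\le B^{-5}\norm\phi_{C^1}\quad\text{for all }\phi .
\]
\end{lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(-1,1)$ satisfy $\sum_{l\in\Z}\zeta(\cdot-l)^2=1$. For $l\ge2$ and $l_1,l_2\in\Z/l\Z$, consider the cutoffs
\[
\zeta(B(\tau)^5-l)\,\zeta\Big(\frac{lx_1}{2\pi}-l_1\Big)\zeta\Big(\frac{lx_2}{2\pi}-l_2\Big),
\]
periodized in $x$. We enumerate them as $\chi_j$, in order of increasing $l$. Then $\sum\chi_j^2=1$, and the supports have bounded overlap. At time $\tau$ there are $O(B^{10})$ active cutoffs. Their indices $j$ are comparable to $B^{15}$, and their supports have space-time diameter $O(B^{-5})$. Their derivatives of order at most $10$ are bounded by $B^C$, because $q\le B$ and $1/\tau\le B$.

Let $u=T\theta$. Let $h_j$ and $u_j$ be the values of $h$ and $u$ at some point of the support of $\chi_j$ with $\tau\le\tau_*$. On that support, $|h-h_j|+|u-u_j|\le CB^{-4}$. Let $\lambda_j=j^J$, with $J$ a large absolute integer, and
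\[
v_j=\sqrt{2h_j}\,\chi_j\cos\big(\lambda_j\,\xi\cdot(x-u_j\tau)\big),\qquad v^0=\sum_jv_j,\qquad v=v^0-\int v^0 .
\]
The active frequencies $\lambda_j$, and the differences of distinct ones, lie between $B^J$ and $B^{CJ}$.

Call a function \emph{oscillatory} if at each time it is a sum of at most $B^C$ terms $H(x)e^{i\lambda\xi\cdot x}$, with $|\lambda|\ge B^J$ and $\norm H_{C^3}\le B^C$. Here $C$ does not depend on $J$. We have $\sum_\eta(1+|\eta|)|\hat H(\eta)|\le C\norm H_{C^3}$, and
\[
|m(\lambda\xi+\eta)-m(\xi)|+\frac1{1+|\lambda\xi+\eta|}\le C\,\frac{1+|\eta|}{|\lambda|}.
\]
Hence for an oscillatory function $f$,
\begin{equation}\label{e:osc}\tag{A.4}
\Big|\int f\Big|+|Tf-m(\xi)f|+|\grad\Delta^{-1}f|+|\grad\Delta^{-1}\Lambda^\alpha f|\le B^{C-J/2},
\end{equation}
where $\Delta^{-1}$ annihilates constants. We fix $J$ so that the right hand side is at most $B^{-10}$.

The functions $v^0$, $Tv\cdot\grad\theta$ and $f_0=(v^0)^2-\sum h_j\chi_j^2$ are oscillatory. So is $\dv(m(\xi)f_0)$, because $m(\xi)\cdot\xi=0$. So is
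\[
(\partial_\tau+u\cdot\grad)v^0-\dv\sum_j\frac\xi2\,\big(\xi\cdot(u-u_j)\big)v_j,
\]
because the terms with a factor $\lambda_j$ cancel. Let
\[
F_1=\sum_j\frac\xi2\big(\xi\cdot(u-u_j)\big)v_j+v^0\big(Tv^0-m(\xi)v^0\big)+m(\xi)\Big(\sum_jh_j\chi_j^2-h\Big).
\]
Then $|F_1|\le CB^{-4}$. Since $Tv\cdot\grad v=\dv(v^0Tv^0)$, we obtain
\[
\partial_\tau v+u\cdot\grad v+Tv\cdot\grad\theta+Tv\cdot\grad v=\dv\big(h\,m(\xi)+F_1\big)+f_1-\int f_1
\]
with $f_1$ oscillatory. The constant is determined by the fact that the left hand side has zero mean. We take
\[
F^+=F+h\,m(\xi)+F_1+\grad\Delta^{-1}(f_1+\nu\Lambda^\alpha v).
\]
The stated estimates follow from \eqref{e:osc}, the bounded overlap of the cutoffs, and $v=\dv\grad\Delta^{-1}v^0$. Differentiating the formulas above shows that the new subsolution has size $B^{CJ}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ci}]
Let $b=4C_3^2$ and $B_i=\tau^{-qb^i}$. Let $\delta_0=e$ and $\delta_{i+1}=e/B_i$, so that $B_i^{-2}\le\delta_{i+1}\le\delta_i/10$. We construct subsolutions $(\theta^{i},F^{i})$ of size $B_i$ such that
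\[
|F^{i}|\le\frac{\delta_i}{20},\qquad|g_i-\delta_i|\le\frac{\delta_i}{10},\qquad\text{where }g_i=\int\bar\theta^2+e-\int(\theta^{i})^2 .
\]
For $i=0$ we take $(\bar\theta,\bar F)$. Given the $i$th subsolution, let $(G_1,G_2)=F^{i}-\int F^{i}$ and
\[
h_\pm=\frac{g_i-\delta_{i+1}}2\mp G_1+G_2 .
\]
Then $0\le h_\pm\le\delta_i$, $|\grad_{x,\tau}h_\pm|\le B_i^3$ and $\int(h_++h_-)=g_i-\delta_{i+1}$. Since $m(1,\pm1)=(\pm\frac12,-\frac12)$, the vector
\[
F^{i}+h_+\,m(1,1)+h_-\,m(1,-1)
\]
does not depend on $x$. We apply Lemma \ref{l:step} with $h_+$ and $B=B_i^3$, and then with $h_-$ and $B=B_i^{3C_3}$. From the resulting flux we subtract the constant vector above. This gives a subsolution of size $B_{i+1}$ with
\[
|F^{i+1}|+|g_{i+1}-\delta_{i+1}|\le2B_i^{-9},
\]
which closes the induction.

The increment $v^{i}=\theta^{i+1}-\theta^{i}$ satisfies $|v^{i}|\le C\delta_i^{1/2}$ and $|\grad v^{i}|\le2B_{i+1}\le2B_{i+1}^2\delta_i^{1/2}$. Hence $\norm{v^{i}}_{C^\beta}\le C\delta_i^{1/2}B_{i+1}^{2\beta}$. With $\beta=1/(100\,qb^2)$, this is at most $Ce^{1/2}\tau^{-1/8}$ for $i=0$, and at most $Ce^{1/2}B_{i-1}^{-1/4}$ for $i\ge1$.

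Thus $\theta^{i}$ converges uniformly to a function $\theta$ which satisfies the stated $C^\beta$ estimate. Since $F^{i}\to0$ and $g_i\to0$, it is a distributional solution and $\int\theta^2=\int\bar\theta^2+e$. Finally, $C^\beta\subset H^{\alpha/2}$ because $\alpha\le\beta$, and
\[
\Big|\int(\theta-\bar\theta)\Lambda^\alpha\bar\theta\Big|\le CB_0\sum_iB_i^{-15}\le e .
\]
Expanding $|\Lambda^{\alpha/2}\bar\theta+\Lambda^{\alpha/2}(\theta-\bar\theta)|^2$ gives the last estimate of the proposition.
\end{proof}

\end{document}
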